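# A uniform isogeny theorem for abelian varieties with real multiplication over complex function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric Frey–Mazur conjecture for abelian varieties with real multiplication, in every dimension and uniformly in the totally real field. We also bound their endomorphism rings, which proves the analogue of Coleman's conjecture for abelian surfaces over complex function fields. All bounds are polynomial in the gonality of the base curve.

## 1. Results

Let $X$ be a smooth projective complex curve of gonality $\gamma$, and let $K=\mathbf C(X)$. Say that an abelian variety $A/K$ is of *Hilbert type* if $A_{\bar K}$ is isogenous to a product of non-isotrivial varieties $A_i$ such that $\operatorname{End}(A_i)\otimes\mathbf Q$ contains a totally real field of degree $\dim A_i$. No field, order, polarization or reduction type is fixed.

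**Theorem A.** For every $n$ there is an effective constant $c(n)$ with the following property. Let $A,A'/K$ be of Hilbert type and of dimension at most $n$.

1. There is a positive integer $m\le(2\gamma)^{c(n)}$ which, for every $N$, kills the cokernel of
$$\operatorname{Hom}_K(A,A')\to\operatorname{Hom}_{\operatorname{Gal}(\bar K/K)}(A[N],A'[N]).$$
2. If $A[N]\cong A'[N]$ as Galois modules for one integer $N>(2\gamma)^{c(n)}$, then $A$ and $A'$ are isogenous over $K$.
3. The discriminant of $\operatorname{End}(A_{\bar K})$, for the trace form on $H_1$, is at most $(2\gamma)^{c(n)}$ in absolute value.

**Corollary B.**

1. Every abelian surface over $K$ with no isotrivial geometric isogeny factor satisfies $|\operatorname{disc}\operatorname{End}(A_{\bar K})|\le(2\gamma)^c$, with $c$ absolute.
2. Let $F$ be a totally real field of degree $d$ and discriminant greater than $(2\gamma)^{c(d)}$. Every curve of gonality at most $\gamma$ in a Hilbert modular variety $\mathrm{SL}(\mathcal O_F\oplus\mathfrak a)\backslash\mathbf H^d$ lies in a proper special subvariety. In particular, on Hilbert modular surfaces of large discriminant, all curves of geometric genus at most one are modular or Shimura curves.

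### Previous work

Bakker and Tsimerman [BT1] proved A(2) for elliptic curves and prime $N$, with an unspecified bound depending on $\gamma$. Composite $N$ is treated, in terms of the genus, in the appendix to [CS]; that paper also raises the problem of making the bound explicit. Sajadi [Sa] treats semistable elliptic curves in every characteristic, with a bound depending on the genus and the characteristic. The paper [BT2] treats abelian surfaces with multiplication by a fixed quaternion order. In all these cases the moduli space of $A$ is a curve.

Rational torsion is uniformly bounded by [BT3] for real multiplication and by Looper and Yap [LY] in general. These results do not address congruences between two varieties. Li [Li] proved results of the type of B(2) for curves of bounded genus on certain *compact* Shimura surfaces. For Coleman's conjecture see [OSZ].

To my knowledge, Theorem A is new for real multiplication in every dimension at least two, and both parts of Corollary B are new. The polynomial bound in A(2) is new even for elliptic curves. We do not treat positive characteristic or general abelian varieties.

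### Method

We start from an idea of Carlton [Ca]. He treats pairs of elliptic curves with isomorphic $N$-torsion as real multiplication by the order of conductor $N$ in $\mathbf Q\times\mathbf Q$, and proposes studying orders in arbitrary products of totally real fields. From this viewpoint, a large congruence and a large field discriminant are the same phenomenon: the monodromy spans an order of large discriminant. We bound that discriminant.

Let $F=\prod F_j$ be a product of totally real fields, of total degree $d$. Put $\Sigma=\operatorname{Hom}(F,\mathbf R)=\coprod\Sigma_j$. Let $\mathbb B=\prod\mathbb B_j$ be a quaternion algebra over $F$, with fixed isomorphisms $\mathbb B\otimes_\sigma\mathbf R\cong M_2(\mathbf R)$ for all $\sigma\in\Sigma$. Its norm-one group $\mathbb B^1$ acts on $\mathbf H^\Sigma$. Discriminants of orders are taken in absolute value, for the form $\operatorname{Tr}_{F/\mathbf Q}\operatorname{tr}(rr')$.

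**Theorem C.** Let $U\subset X$ be cofinite. Let $\pi_1(U)\to\mathbb B^1$ be a homomorphism whose image $\Gamma$ lies in an order, and let $f=(f_\sigma):\widetilde U\to\mathbf H^\Sigma$ be equivariant and holomorphic. Assume that no $f_\sigma$ is constant and that no two of them differ by a real Möbius transformation. Then $R=\mathbf Z[\Gamma]\subset\mathbb B$ is an order of discriminant at most $(2\gamma)^{c(d)}$.

If the discriminant is large, short elements of $\Gamma$ can act irreducibly only in tubes around certain special subvarieties. We control the curve in these tubes, including the parts that run into the cusps. This gives an isoperimetric inequality which a low-degree map to $\mathbf P^1$ would violate. The use of volume estimates in tubes goes back to [HT] and [BT1]. The use of test functions from $\mathbf P^1$ to bound gonality goes back to Yang–Yau and Li–Yau; compare [Ab].

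We use two analytic results.

**[MS]** On a minimal surface immersed in Euclidean space, compactly supported Lipschitz functions satisfy $\|\phi\|_2\le C\|\nabla\phi\|_1$. This applies to holomorphic curves, since branch points can be removed by cutoffs.

**[GNY, Theorem 1.1]** Let $\mu$ be a finite non-atomic Borel measure on the round sphere, and let $k\ge1$. There are $k$ annuli $\{r_i\le\operatorname{dist}(\cdot,x_i)<R_i\}$, each of measure at least $c\mu(S^2)/k$, whose doubles $\{r_i/2\le\operatorname{dist}(\cdot,x_i)<2R_i\}$ are disjoint. Here $c>0$ is absolute.

## 2. Cusps

Sections 2–6 prove Theorem C. Constants $C,c>0$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d$.

Through $f$, a $\Gamma$-invariant function on $\mathbf H^\Sigma$ gives a function on $U$. We compute $\nabla$ and $\Delta$ in a local holomorphic coordinate. All integrands are densities, integrated over $U$ unless otherwise indicated. Put
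$$e_\sigma=\frac{|f_\sigma'|^2}{(\operatorname{Im}f_\sigma)^2},\qquad e_I=\sum_{\sigma\in I}e_\sigma,\qquad e=e_\Sigma,\qquad\mathcal A=\int e .$$
By the Schwarz lemma, $0<\mathcal A<\infty$.

**Lemma 1.** Let $v,b_1,b_2\ge0$ be locally integrable on $U$, with $b_1$ integrable and $\Delta v\le b_1-b_2$ as distributions. Then $\int b_2\le\int b_1$.

*Proof.* Near a puncture choose a subharmonic $v_1$ with $\Delta v_1=b_1$. Then $v-v_1$ is superharmonic and bounded below, so it extends superharmonically across the puncture. Thus $b_1-\Delta v$ is a positive measure on $X$. It dominates $b_2$ and has mass $\int b_1$. ∎

For $z\in\mathbf H^\Sigma$, choose $k_\sigma\in\mathrm{SL}_2(\mathbf R)$ with $k_\sigma i=z_\sigma$. Let $\|r\|_\sigma$ be the Frobenius norm of $k_\sigma^{-1}r_\sigma k_\sigma$, and let $\|r\|=\max_\sigma\|r\|_\sigma$. These norms depend on $z$. They are submultiplicative, and
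$$|\operatorname{tr}(rr')_\sigma|\le\|r\|_\sigma\|r'\|_\sigma,\qquad\|g\|_\sigma^2=2\cosh\operatorname{dist}(z_\sigma,g_\sigma z_\sigma)\quad(g\in\mathbb B^1).$$
If $z_\sigma$ moves a distance $\delta$, the largest factor by which the norm of a real matrix changes is $\exp\delta$.

Write $\operatorname{gm}$ for the geometric mean of absolute values. A nonzero algebraic integer has $\operatorname{gm}\ge1$ over its conjugates. Let $R_j$ be the projection of $R$ to $\mathbb B_j$, and put
$$N_j(r)=\operatorname{gm}_{\sigma\in\Sigma_j}\|r\|_\sigma,\qquad h_j=\sup_{0\ne n\in R_j,\ n^2=0}N_j(n)^{-1},\qquad h=\Big(\sum_jh_j^{-1}\Big)^{-1}.$$
If $R_j$ has no nonzero nilpotents, set $h_j=h=0$. These functions are $\Gamma$-invariant, and $h\le\min h_j\le dh$.

A non-nilpotent $r\in R_j$ has nonzero trace or determinant, so $N_j(r)>1/2$. Hence
$$N_j(r)\ge\frac1{2\max(1,h_j)}\qquad(0\ne r\in R_j).\tag{1}$$
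Nilpotents $n,n'\in R_j$ that are not $F_j$-proportional have $\operatorname{tr}(nn')\ne0$, so
$$N_j(n)N_j(n')\ge1.\tag{2}$$
Thus $\{h_j>1\}$ is a disjoint union of horoballs. On each of them $h_j=1/N_j(n)$ for a single $n$. A *cusp* will mean a choice of one horoball for each $j$. Every point with $h>1$ belongs to a unique cusp.

On a horoball, $y_\sigma=1/\|n\|_\sigma$ equals $|\operatorname{Im}\xi_\sigma|$, where $\xi_\sigma$ is a real Möbius coordinate in which $n=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Therefore $\eta_\sigma=\nabla\log y_\sigma$ satisfies
$$|\eta_\sigma|^2=e_\sigma=-\Delta\log y_\sigma .$$

On $\{h>1\}$, give $\sigma\in\Sigma_j$ the weight $\omega_\sigma=h/(|\Sigma_j|h_j)$. These weights sum to one, and $\bar\eta:=\nabla\log h=\sum\omega_\sigma\eta_\sigma$. Expanding $\Delta(1/h)=\sum\Delta(1/h_j)$ shows that $-\Delta h/h$ is the weighted variance of the $\eta_\sigma$ within the factors plus twice their variance between the factors. With $\mathcal V=\max|\eta_\sigma-\eta_{\sigma'}|^2$, this gives
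$$(\min\omega_\sigma)\,h\mathcal V\lesssim-\Delta h\lesssim h\mathcal V,\qquad|\nabla\log h|^2+|\Delta\log h|\lesssim e.\tag{3}$$

**Lemma 2.** We have $\int_{h_j\ge3}h_j^{1/2}e_{\Sigma_j}\lesssim\mathcal A$. Consequently $\int_{h\ge3}h^{1/2}e\lesssim\mathcal A$.

*Proof.* On a horoball, $\Delta h_j^{1/2}\le-h_j^{1/2}e_{\Sigma_j}/(4d)$. Apply Lemma 1 to $h_j^{1/2}$, cut off smoothly between $h_j=2$ and $h_j=3$. The Laplacian is $O(e)$ in the cutoff region. ∎

## 3. Special forms and their tubes

We use parameters $Q,P,Y$ and an integer $a$. Each of $P,Y,Q^a$ is a sufficiently large power of the preceding term in the list $Q,P,Y,Q^a$. The exponents are chosen in this order and depend only on $d$. The constants $C,c$ do not depend on these exponents. We also require $Q\ge Q_*=(2\gamma)^{c_1}$, where $c_1=c_1(d)$ is chosen last.

The ring $\mathcal O=R\cap F$ contains $\operatorname{tr}R$, since $\operatorname{tr}g=g+g^{-1}$. Put $|x|=\max|x_\sigma|$, and let $F(t)$ be the $\mathbf Q$-span of $\{x\in\mathcal O:|x|\le t\}$. For some $Q=Q_*^{a^i}$ with $0\le i<d$, we have
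$$E:=F(Q)=F(Q^a).\tag{4}$$
Fix this $Q$. Then $E$ is a subalgebra of $F$, and $\mathcal O\cap E$ is an order in $E$ of discriminant at most $Q^C$.

Suppose $E$ contains an idempotent $\iota\ne0,1$. Then $m\iota\in\mathcal O$ for a positive integer $m\le Q^C$, so $R\supset m\iota R\times m(1-\iota)R$. Theorem C follows by induction on $d$.

**Assume from now on that $E$ is a field.** The fibres of $\Sigma\to\operatorname{Hom}(E,\mathbf R)$, called *blocks*, have equal size. A *pair* $\alpha=(\sigma,\sigma')$ consists of two distinct elements of one block.

**Lemma 3.** Let $x\in\mathcal O$, and let $\delta_\tau>0$ be numbers indexed by the blocks, with $\operatorname{gm}(\delta_\tau)\le Q^{a/2}$. If $|x_\sigma-x_{\sigma'}|\le\delta_\tau$ for every pair in every block $\tau$, then $x\in E$.

*Proof.* Minkowski's theorem gives $0\ne b\in\mathcal O\cap E$ with $|b_\tau|\delta_\tau\lesssim Q^{1+a/2}$ for all $\tau$. The lattice $\mathcal O\cap E$ has covering radius $O(Q)$, so it contains $b'$ with $|bx-b'|\lesssim Q^{1+a/2}$. By (4), $bx-b'\in E$. ∎

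A *form* is an $E$-subalgebra $B\subset\mathbb B$ with $B\otimes_EF=\mathbb B$. It is a quaternion algebra over $E$, and
$$B=\{r\in\mathbb B:\operatorname{tr}(rB)\subset E\}.$$
For each pair $\alpha$, Skolem–Noether gives $g_\alpha\in\mathrm{GL}_2(\mathbf R)$ with $b_{\sigma'}=g_\alpha b_\sigma g_\alpha^{-1}$ for all $b\in B$. Define
$$u_\alpha=\frac{|g_\alpha z_\sigma-z_{\sigma'}|^2}{4|\operatorname{Im}g_\alpha z_\sigma|\operatorname{Im}z_{\sigma'}},\qquad u_B=\sum_\alpha u_\alpha .$$
Let $\delta_\alpha$ be the distance from $z_{\sigma'}$ to $g_\alpha z_\sigma$, the latter reflected into $\mathbf H$ if necessary. Then $u_\alpha=\sinh^2(\delta_\alpha/2)$ if $\det g_\alpha>0$, and $u_\alpha=\cosh^2(\delta_\alpha/2)$ otherwise. For $0\ne b\in B$,
$$\left|\log\frac{\|b\|_\sigma}{\|b\|_{\sigma'}}\right|\le\delta_\alpha\le\min\big(2\sqrt{u_\alpha},\ \log(4+4u_\alpha)\big).\tag{5}$$

**Lemma 4.** There is $C_0=C_0(d)$ with the following property. Suppose the elements of $S\subset\Gamma$ have norm at most $Q$ at $z$, and have no common complex eigenvector at some place $\sigma_0$. Then there are products $b_1,\dots,b_4$, each of at most three elements of $S$, such that
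$$|\det(\operatorname{tr}b_ib_k)_\sigma|\ge Q^{-C_0}\quad\text{for every }\sigma.\tag{6}$$
Their $E$-span is a form $B$, the ring $R\cap B$ is an order of $B$ of discriminant at most $Q^{C_0}$, and $u_B(z)<Q^{C_0}$.

*Proof.* By Burnside's theorem, $S$ generates $M_2(\mathbf C)$ at $\sigma_0$. Words of length at most three therefore contain a basis $b_1,\dots,b_4$. By (4), the traces of products of at most three $b_i$ lie in $E$.

The Gram determinant is thus a nonzero integer of the field $E$, of size at most $Q^C$. This proves (6). It also shows that the $b_i$ are an $F$-basis of $\mathbb B$. Their $E$-span is $\{r:\operatorname{tr}(rb_i)\in E\text{ for all }i\}$, which contains $1$ and all $b_ib_k$. So it is a form.

The inclusion $R\cap B\supset\sum(\mathcal O\cap E)b_i$ bounds the discriminant. By (6), at every place the norm of a real combination of the $b_i$ is within a factor $Q^C$ of its largest coefficient. Hence $\exp\delta_\alpha\le Q^C$ for every pair. ∎

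Call a form $B$ *special* if $R_B=R\cap B$ is an order of $B$ of discriminant at most $Q^{C_0}$. The group $\Gamma$ permutes the special forms. If $E=F$ and a special form exists, Theorem C is proved. **We assume that either $E\ne F$ or no special form exists, and derive a contradiction.** The rest of §3 and §4 are needed only when special forms exist, so there we take $E\ne F$.

Choose a smooth nondecreasing function $\mathsf m(h)$, equal to $1$ for $h\le Y$ and to $(h/Y)^2$ for $h\ge2Y$. Choose it so that $\log\mathsf m$ has bounded first and second derivatives in $\log h$. For special $B$, define the *tube*
$$\mathcal T_B=\{u_B\,\mathsf m(h)\le3P\}.$$
The factor $\mathsf m$ narrows the tubes in the cusps, where they would otherwise overlap. Put $L=4Y\sqrt P$. On $\mathcal T_B$,
$$u_B\le3P,\qquad h\sqrt{u_B}\le L.\tag{7}$$

Choose one place in each block and use these places to norm $B\otimes\mathbf R$. The covolume of $R_B$ is then at most $Q^C$, independently of $z$. By (5) and Minkowski's second theorem,
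$$\text{on }\mathcal T_B,\text{ the successive minima of }(R_B,\|\cdot\|)\text{ have product at most }P^C.\tag{8}$$
Since $B$ is simple, it injects into each $\mathbb B_j$. Thus (1) and (8) show that the tubes are locally finite.

A *wall* is a line $En$, where $n\in R$ is nilpotent and there is $r\in R$ such that
$$x=\operatorname{tr}(nr)\in E^\times,\qquad\operatorname{gm}(x)\le Q^{C_0}.\tag{9}$$
All components of $n$ are nonzero, so a wall determines a cusp. On that cusp define $s=(s_\alpha)$ by
$$s_\alpha=\log(y_\sigma/y_{\sigma'}),\qquad y_\sigma=1/\|n\|_\sigma .$$
This depends only on the wall. We use the Euclidean norm of $s$.

On this cusp $h_j=1/N_j(\lambda n)$ for some $\lambda\in F_j^\times$, and $\lambda x$ is integral. Hence $1\le h_jN_j(n)\le Q^{C_0}$. Where $|s|\le1$, the numbers $N_j(n)$ are mutually comparable. By (3), on $\{h>1,\ |s|\le1\}$ we therefore have
$$\operatorname{gm}(y_\sigma)\lesssim h,\qquad h\mathcal V\le Q^C(-\Delta h).\tag{10}$$

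**Lemma 5.** If $z\in\mathcal T_B$ and $h(z)\ge Y$, then $B$ contains a wall belonging to the cusp of $z$. For this wall, $|s|\le2\sqrt{u_B}$.

*Proof.* Suppose all nonzero elements of $R_B$ have norm at least $1/2$. By (8), $B$ is spanned by elements $b\in R_B$ of norm at most $P^C$. Take a nonzero nilpotent $n'\in R_1$ with $N_1(n')\le1/Y$. Each $\operatorname{tr}(n'b)$ is an integer of $F_1$ with $\operatorname{gm}<1$, so it vanishes. This forces $n'=0$, a contradiction.

So there is $0\ne n\in R_B$ with $\|n\|<1/2$. It is nilpotent, and by (2) it belongs to the cusp of $z$.

Let $\mathfrak a=\{\lambda\in E:\lambda n\in R_B\}$, with trace dual $\mathfrak a^*$. Their covolumes have product one. Minkowski's theorem gives nonzero $\lambda\in\mathfrak a$ and $\mu\in\mathfrak a^*$ with $\operatorname{gm}(\lambda\mu)\le1$. Since $\mathfrak an$ is saturated in $R_B$, there is $r_0$ in the dual lattice of $R_B$ with $\operatorname{tr}(nr_0)=\mu$. Then $\lambda n$ and $\operatorname{disc}(R_B)r_0$ satisfy (9). The last assertion follows from (5). ∎

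**Lemma 6.** (a) Distinct walls of one cusp have disjoint sets $\{|s|\le1\}$.

(b) Distinct special forms have disjoint tubes.

*Proof.* (a) Take data $(n,r,x)$ and $(n',r',x')$ as in (9), with $n'=\lambda n$ and $\lambda\in F^\times$. If the two sets meet, then $|\lambda_\sigma|\asymp|\lambda_{\sigma'}|$ for every pair. Both
$$\lambda x=\operatorname{tr}(n'r)\qquad\text{and}\qquad\lambda^{-1}x'=\operatorname{tr}(nr')$$
lie in $\mathcal O\cap F^\times$. Their product is $xx'$, so $\operatorname{gm}(\lambda x)\le Q^{2C_0}$. Lemma 3, with $\delta_\tau=2\max_{\sigma\in\tau}|(\lambda x)_\sigma|$, gives $\lambda x\in E$. So the walls coincide.

(b) Let $z\in\mathcal T_B\cap\mathcal T_{B'}$. If $h(z)\le2L$, then by (1) and (8) both forms are spanned by elements of $R$ of norm at most $Y^C$. By (4), $\operatorname{tr}(BB')\subset E$. Hence $B=B'$.

If $h(z)>2L$, then Lemma 5, (7) and part (a) show that $B$ and $B'$ contain a common wall $En$. Let $r\in R_B$, $r'\in R_{B'}$ and $x,x'$ be the elements constructed in Lemma 5, with corresponding nilpotents $n$ and $n'=\lambda n$. Here $\lambda\in E^\times$. As in (a), $x''=\operatorname{tr}(nr')\in E^\times$ has $\operatorname{gm}(x'')\le Q^{2C_0}$.

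Identify $B=M_2(E)$ and $\mathbb B=M_2(F)$ so that $n=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. There is an $E$-algebra isomorphism $B\to B'$ fixing $n$. By Skolem–Noether it is conjugation by $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ for some $b\in F$. Matrix multiplication gives
$$\operatorname{tr}\big(n(rr'-r'r)\big)\in\mathcal O\cap(2xx''b+E).\tag{11}$$
In the corresponding coordinates,
$$u_\alpha=\frac{|\xi_\sigma-\xi_{\sigma'}|^2}{4y_\sigma y_{\sigma'}}.\tag{12}$$
The same formula holds for $B'$ with $\xi-b$ in place of $\xi$. By (7), $|b_\sigma-b_{\sigma'}|\lesssim y_\sigma L/h$ for every pair. By (10), Lemma 3 applies to the element (11), with $\operatorname{gm}(\delta_\tau)\le Q^CL$. Thus $b\in E$ and $B=B'$. ∎

## 4. The curve inside the tubes

For a wall put $t=hs$. Define a density $w$ to be $|\nabla t|^2$ where $h\ge8L$ and $|t|\le2L$ for some wall, and zero elsewhere. The wall is unique by Lemma 6(a).

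**Lemma 7.** We have $\int w\le Q^CL^{3/2}\mathcal A$.

*Proof.* The function $\psi(t)=L(\sqrt{L^2+|t|^2}-L)$ is convex. Its Hessian is at most $1$ everywhere, and at least $c$ for $|t|\le2L$. Writing $\psi'$ for its gradient,
$$0\le\psi\le L|t|,\qquad|\psi'|\le L,\qquad0\le t\cdot\psi'-\psi\le\min(L^2,L|t|).$$
Let $\kappa(s)$ be a smooth cutoff, equal to $1$ for $|s|\le1/4$ and to $0$ for $|s|\ge1/2$. On $\{h>1\}$ put
$$\Psi=\sum_{\text{walls}}\psi(t)\kappa(s).$$
By Lemma 6(a), this is a smooth $\Gamma$-invariant function with $0\le\Psi\le Lh$.

We have $\nabla s_\alpha=\eta_\sigma-\eta_{\sigma'}$ and $\Delta s_\alpha=-\nabla s_\alpha\cdot(\eta_\sigma+\eta_{\sigma'})$. Where $|s|\le1$, these identities and (3) give
$$\nabla t=t\bar\eta+h\nabla s,\qquad\Delta t=O(h\mathcal V),\qquad\Delta\kappa=-2\bar\eta\cdot\nabla\kappa+O(\mathcal V).$$
Therefore
$$\Delta(\psi\kappa)=\kappa\operatorname{Hess}\psi(\nabla t,\nabla t)+2(t\cdot\psi'-\psi)\,\bar\eta\cdot\nabla\kappa+O(Lh\mathcal V).$$
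The middle term is $O(L^{3/2}h^{1/2}e)$. By (10), for a suitable $C$ the nonnegative function $v=Q^CLh-\Psi$ satisfies
$$\Delta v\le-cw+O(L^{3/2}h^{1/2}e).$$
Cut $v$ off between $h=2$ and $h=3$. There the resulting Laplacian is $O(Q^CLe)$. Lemmas 1 and 2 finish the proof. ∎

Fix a special $B$ and write $u=u_B$. By the hypothesis of Theorem C, no $u_\alpha$ vanishes identically along $f$. Each $u_\alpha$ is a positive smooth function times the squared modulus of a holomorphic function. So $p_\alpha=u_\alpha/u$ extends smoothly over $\widetilde U$, and $\sum p_\alpha=1$.

Away from zeros, $\Delta\log u_\alpha=e_\sigma+e_{\sigma'}$. Hence
$$\Delta\log u=q:=\sum_\alpha\left(p_\alpha(e_\sigma+e_{\sigma'})+\frac{|\nabla p_\alpha|^2}{p_\alpha}\right),\tag{13}$$
with additional positive point masses at the zeros of $u$. Also $|\nabla u_\alpha|^2\lesssim u_\alpha(1+u_\alpha)(e_\sigma+e_{\sigma'})$. So for some $C_1=C_1(d)\ge1$,
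$$|\nabla\log u|^2\le C_1(1+1/u)\min(q,e).\tag{14}$$

Let $q^*=q$ where $h<Y$ and $u_B\le2Q^{C_0}$ for some special $B$, and let $q^*=0$ elsewhere. By Lemma 6(b), this is a well-defined density on $U$.

**Proposition 8.** With $\nu=1/(2C_1)$, we have $\int q^*\le P^{-\nu/2}\mathcal A$.

*Proof.* Let $\theta$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define $\varphi\ge0$ by
$$\varphi'(\ell)=-(1+\exp\ell)^{-\nu}\theta(\ell-\log P),\qquad\varphi(+\infty)=0.$$
Set $v=\sum_B\varphi(\log(u_B\mathsf m))$, summing over special forms. The summands are supported in the disjoint tubes. Zeros of $u_B$ contribute negative point masses to $\Delta v$. Elsewhere, with $\ell=\log(u\mathsf m)$,
$$\Delta v=\varphi'\Delta\ell+\varphi''|\nabla\ell|^2 .$$

*Where $h<Y$.* Here $\mathsf m=1$. By (13), (14) and the choice of $\nu$,
$$\Delta v\le-\tfrac12|\varphi'|q+CP^{-\nu}e .$$

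*Where $h\ge Y$.* We have $-1\le\varphi'\le0$ and $|\varphi''|\lesssim\min(1,u\mathsf m)$. By (3) and (13),
$$\Delta v\le Ce+C\min(1,u\mathsf m)|\nabla\log u|^2.\tag{15}$$
If $h\le8L$, then $\mathsf m\lesssim P$, and (14) bounds the right side by $CPe$.

If $h>8L$, use the wall of Lemma 5 and coordinates as in (12). By (7), $|t|\le2L$ and $u<1$. In particular $\operatorname{Im}\xi_\sigma$ and $\operatorname{Im}\xi_{\sigma'}$ have the same sign for each pair. By the Cauchy–Riemann equations,
$$|(\xi_\sigma-\xi_{\sigma'})'|=|\nabla(y_\sigma-y_{\sigma'})|\lesssim y_\sigma\big(|\nabla t|/h+|s|\sqrt e\big).$$
Differentiating the square root of (12) gives $|\nabla\sqrt u|^2\lesssim w/h^2+ue$. So the right side of (15) is $O(e+w/Y^2)$.

Lemmas 1, 2 and 7 now give
$$\int_{h<Y}|\varphi'|q\lesssim\big(P^{-\nu}+PY^{-1/2}+Q^CL^{3/2}Y^{-2}\big)\mathcal A\lesssim P^{-\nu}\mathcal A .$$
Where $q^*\ne0$, we have $|\varphi'|\gtrsim Q^{-C_0\nu}$. Since $P$ is a large power of $Q$, the proposition follows. ∎

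## 5. An isoperimetric lemma

Let $\emptyset\ne I\subset\Sigma$. Let $W$ be a Euclidean space of dimension at most $d$, possibly a point, or a hyperbolic plane with distances multiplied by a factor at least $1$. Let $G$ act properly discontinuously on $\mathbf H^I\times W$, through $\mathrm{PSL}_2(\mathbf R)^I\times\operatorname{Isom}(W)$.

Let $S\subset U$ be open, let $\widetilde S\to S$ be a $G$-covering, and let $\Phi=(f_I,\mathbf k):\widetilde S\to\mathbf H^I\times W$ be smooth and equivariant. Assume that $f_I$ is holomorphic, with area density $e_I$.

**Lemma 9.** Let $\chi:S\to[0,1]$ be Lipschitz with compact support. Suppose that for each point $\zeta$ in the $\Phi$-image of the preimage of $\operatorname{supp}\chi$:

- (a) at most $M$ elements of $G$ move $\zeta$ by at most $4$;
- (b) in each factor of $\mathbf H^I$, the elements moving $\zeta$ by at most $\varrho$ have a common fixed point in $\mathbf P^1(\mathbf C)$.

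There is $C(d,M)$ such that, if $\varrho\ge C(d,M)\log(2+\int_{\chi>0}e_I)$, then
$$\int\chi e_I\lesssim\int(|\nabla\chi|+\chi|\nabla\mathbf k|)\sqrt{e_I}.$$
The implied constant does not depend on $M$.

*Proof.* Call the two integrals $\mathcal I$ and $\mathcal J$. Choose a maximal $1$-separated set $\{\zeta_i\}$ in the image of $\operatorname{supp}\chi$ in $G\backslash(\mathbf H^I\times W)$. The unit balls around these points cover the image. The balls of radius $2$ have overlap bounded in terms of $d$.

Fix a small $\delta>0$. Call $i$ *light* if the part of $\{\chi>0\}$ over $B(\zeta_i,2)$ has $e_I$-area at most $\delta^2$. Otherwise call it *heavy*.

For light $i$, choose a lift $\tilde\zeta_i$ and consider on $\widetilde S$ the compactly supported function
$$\phi=\chi\cdot\min\big(1,(2-\operatorname{dist}(\Phi,\tilde\zeta_i))_+\big).$$
Its support projects to $S$ with multiplicity at most $M$. On a ball of radius $2$ in $\mathbf H^I$, the metric is comparable to the Euclidean metric of a centred polydisc. So [MS] and Cauchy–Schwarz give
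$$\int_{\widetilde S}\phi e_I\lesssim\sqrt M\,\delta\int_{\widetilde S}|\nabla\phi|\sqrt{e_I}.$$
Summing, the light unit balls contribute at most $CM^{3/2}\delta(\mathcal I+\mathcal J)$ to $\mathcal I$.

The number of heavy indices is $n\lesssim\delta^{-2}\int_{\chi>0}e_I$. Suppose $n\ge1$. A subgroup of $\mathrm{PSL}_2(\mathbf R)$ fixing a point of $\mathbf P^1(\mathbf C)$ preserves a primitive of the area form of norm at most $1$. One takes $dx/y$ if it fixes $\infty$, and $(\cosh r-1)d\theta$ in polar coordinates if it fixes an interior point. By (b), over $B(\zeta_i,\varrho/2)$ we obtain a one-form $\beta_i$ on $S$ with
$$d\beta_i=e_I,\qquad|\beta_i|\lesssim\sqrt{e_I}.$$

For heavy $i$ put
$$w_i=\Big(\exp(-\delta\operatorname{dist}(\cdot,\zeta_i))-\frac1{4n}\Big)_+,\qquad\phi_i=\frac{w_i}{\max(1/2,\sum_lw_l)}.$$
These are supported within distance $\delta^{-1}\log(4n)$ of $\zeta_i$. This is less than $\varrho/2$ if $C(d,M)$ is large enough in terms of $\delta$. The sum $\sum\phi_i$ is at most $1$, and equals $1$ on the heavy unit balls. After pulling back to $S$,
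$$\sum|\nabla w_i|\le\delta\Big(\sum w_i+\tfrac14\Big)(\sqrt{e_I}+|\nabla\mathbf k|),$$
so $\sum|\nabla\phi_i|\lesssim\delta(\sqrt{e_I}+|\nabla\mathbf k|)$. Stokes' theorem for $\chi\sum\phi_i\beta_i$ shows that the heavy unit balls contribute at most $C(\mathcal J+\delta\mathcal I)$.

Choose $\delta$ small in terms of $d$ and $M$, add the two bounds, and absorb the terms in $\mathcal I$. ∎

## 6. Proof of Theorem C

**Proposition 10.** For each $\varepsilon>0$ there is $C(d,\varepsilon)$ with the following property. If $Q$ is large enough in terms of $d,\varepsilon$, there is a density $\mathcal E\ge0$ with $\int\mathcal E\le\varepsilon\mathcal A$ such that
$$\int\chi e\le C\int|\nabla\chi|\sqrt e+\int\chi\mathcal E\tag{16}$$
for every Lipschitz $\chi:X\to[0,1]$ satisfying
$$\log Q\ge C(d,\varepsilon)\log\Big(2+\int_{\chi>0}e\Big).$$
The constant in (16) does not depend on $\varepsilon$.

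*Proof.* There are cutoffs at the punctures with Dirichlet energy tending to zero. So we may assume that $\chi$ has compact support in $U$.

Fix $H=H(d,\varepsilon)\ge3$, to be chosen below; we may assume $2H<Y$. Let $\theta_j$ be a smooth cutoff in $\log h_j$, equal to $0$ for $h_j\le H$ and to $1$ for $h_j\ge2H$. For a set $J$ of factors, put
$$\theta_J=\prod_{j\in J}\theta_j\prod_{j\notin J}(1-\theta_j),\qquad e^*=\sum_je_{\Sigma_j}\mathbf 1_{h_j\ge H}.$$
Then $|\nabla\theta_J|\lesssim\sqrt{e^*}$, and Lemma 2 gives $\int e^*\lesssim H^{-1/2}\mathcal A$.

On $\{h<Y\}$, let $\vartheta$ be the sum over special $B$ of a smooth cutoff in $\log u_B$, equal to $1$ for $u_B\le Q^{C_0}$ and to $0$ for $u_B\ge2Q^{C_0}$. At most one term is nonzero, and $|\nabla\vartheta|\lesssim\sqrt{q^*}$ by (14). If there are no special forms, take $\vartheta=q^*=0$. We have a partition of unity on $U$:
$$1=\sum_{J\ne\emptyset}\theta_J+\theta_\emptyset(1-\vartheta)+\sum_\alpha\theta_\emptyset\vartheta p_\alpha .$$
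Apply Lemma 9 to $\chi$ times each term, with $\varrho=\log Q$. An element moving $z_\sigma$ by at most $\varrho$ has $\|g\|_\sigma\le\sqrt{2Q}<Q$.

*The term $\theta_\emptyset(1-\vartheta)$.* Take $I=\Sigma$, let $W$ be a point, and let $G$ be the image of $\Gamma$. All $h_j\le2H$ on the support, so (1) gives (a) with $M=M(d,H)$. If (b) failed at a point, Lemma 4 would make $\vartheta=1$ near that point. So (b) holds on the support.

*The term $\theta_\emptyset\vartheta p_\alpha$, with $\alpha=(\sigma,\sigma')$.* Keep $I$ and $G$. Let $W$ be $\mathbf H$ with distances multiplied by $\Lambda=Q^{C_0+1}$, and let $\mathbf k=f_\sigma$. Condition (a) holds as before.

The elements in (b) now move $z_\sigma$ by at most $\varrho/\Lambda$. After conjugation at $\sigma$, products of at most three of them lie within $O(\varrho/\Lambda)$ of $\mathrm{SO}(2)$. Since $\mathrm{SO}(2)$ spans only a plane, any four such products have Gram determinant $O(\varrho/\Lambda)$ at $\sigma$. This is incompatible with (6), so (b) holds. By (13), the additional error is controlled by
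$$\theta_\emptyset\vartheta\big(|\nabla p_\alpha|+\Lambda p_\alpha\sqrt{e_\sigma}\big)\lesssim\Lambda\sqrt{q^*}.$$

*The term $\theta_J$, with $J\ne\emptyset$.* Let $I$ be the set of places of the factors outside $J$. On the support, $e\le e_I+e^*$, so we may assume $I\ne\emptyset$.

Work separately over each $\Gamma$-orbit of tuples of horoballs in the factors $J$. Take $W=\mathbf R^{\Sigma\setminus I}$ and $\mathbf k=(\log y_\sigma)_{\sigma\notin I}$. Then $|\nabla\mathbf k|^2\le e^*$ on the support. The stabilizer of the tuple is triangular in the factors $J$. It acts on $W$ by the translations $(2\log|\lambda_\sigma|)$, where $\lambda$ is a diagonal entry. Let $G$ be its image acting on $\mathbf H^I\times W$.

The components of $\lambda$ are algebraic units of degree at most $d$. There are boundedly many such units with bounded conjugates. Together with (1) in the other factors, this proves proper discontinuity and (a).

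If (b) failed, it would fail for a finite set of elements. Their diagonal parts have norm at most $\sqrt{2Q}$ at the places outside $I$. Moving those coordinates far enough into the cusp makes all their norms less than $Q$. Lemma 4 would then give (6) at a place where all the matrices are triangular, which is impossible.

Adding the resulting inequalities gives (16) with
$$\mathcal E=C\big(\sqrt{e^*}+\Lambda\sqrt{q^*}\big)\sqrt e .$$
By Proposition 8 and Cauchy–Schwarz,
$$\int\mathcal E\lesssim(H^{-1/4}+\Lambda P^{-\nu/4})\mathcal A .$$
We may take $\Lambda P^{-\nu/4}\le1/Q$. Choosing $H$ and then $Q$ large proves the proposition. ∎

Let $\pi:X\to\mathbf P^1$ have degree $\gamma$. Take a large constant $b=b(d)$ and a small constant $\varepsilon=\varepsilon(d)$, and put $k=\lceil\mathcal A/(b\gamma)\rceil$. We claim that there is a Lipschitz $\chi:X\to[0,1]$ with
$$\int\chi e\ge\frac{c\mathcal A}k,\qquad\int_{\chi>0}\Big(e+\frac{\mathcal E}\varepsilon\Big)\le\frac{2\mathcal A}k\le2b\gamma,\qquad\int|\nabla\chi|^2\lesssim\frac{\mathcal A}{bk}.\tag{17}$$

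If $k=1$, take $\chi=1$. Otherwise $\mathcal A/k\ge b\gamma/2$, and we apply [GNY] to $\pi_*e$. For each annulus there is a piecewise linear function of the distance which equals $1$ on it, vanishes outside its double, and has Dirichlet energy $O(1)$. The pullbacks have energy $O(\gamma)$, and their positivity sets are disjoint. One of the $k$ pullbacks therefore satisfies (17).

Since $Q\ge(2\gamma)^{c_1}$ with $c_1$ large, Proposition 10 applies to $\chi$. Substituting (17) in (16) and using Cauchy–Schwarz gives
$$c\le Cb^{-1/2}+2\varepsilon .$$
This is false for large $b$ and small $\varepsilon$. The contradiction proves Theorem C. ∎

## 7. Abelian varieties

Let $A$ be of Hilbert type and of dimension at most $n$. Put $K'=K(A[3])$. This field has gonality at most $3^{4n^2}\gamma$, and all geometric endomorphisms of $A$ are defined over it [Si]. Spread $A$ out over an open curve $U$ with function field $K'$. Let $V$ be the first integral homology of a fibre, with monodromy group $\Gamma$.

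Real multiplication splits $V_{\mathbf R}$ into polarized variations $V_i$ of rank two. Such a variation has constant period map exactly when its monodromy is reducible over $\mathbf C$. Indeed, a constant period is a fixed point. Conversely, a fixed point gives a bounded invariant primitive as in Lemma 9, and Stokes' theorem with cutoffs at the punctures shows that the area is zero.

Absolute irreducibility is preserved by Galois conjugation. Since each factor of $A$ is non-isotrivial, every $V_i$ is therefore absolutely irreducible and has nonconstant period map. It follows that $\mathbb B=\mathbf Q[\Gamma]\subset\operatorname{End}(V_{\mathbf Q})$ satisfies
$$\mathbb B\otimes\mathbf R=\prod_\sigma M_2(\mathbf R),$$
with one factor for each isomorphism class among the local systems $V_i$. So $\mathbb B$ is an algebra of the kind in Theorem C, with $d\le n$.

Suppose the period maps of two different factors differed by a real Möbius transformation. Their representations would then be conjugate up to a sign character. For $g\in\Gamma$, the element $(g+g^{-1}-2)/3$ preserves $V$, so $(\operatorname{tr}g_\sigma-2)/3$ is an algebraic integer. Thus $\operatorname{tr}g_{\sigma'}=-\operatorname{tr}g_\sigma$ is impossible, and the character is trivial. The two local systems would be isomorphic, a contradiction.

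Theorem C now shows that $R=\mathbf Z[\Gamma]$ has discriminant $D\le(2\gamma)^{c(n)}$.

By the theorem of the fixed part [De, §4.1], each $\operatorname{Hom}_\Gamma(V_i,V_k)$ is a real Hodge structure of weight zero. It has dimension at most one, so it has type $(0,0)$. Morphisms of the integral variations come from homomorphisms of abelian schemes [De, §4.4]. Hence
$$\operatorname{End}_\Gamma(V)=\operatorname{End}(A_{K'})=\operatorname{End}(A_{\bar K}).\tag{18}$$

We use the standard averaging operator for a separable algebra. Let $r_i$ be a $\mathbf Z$-basis of $R$, with trace-dual basis $r_i^*$. Then $Dr_i^*\in R$. Computing with matrix units over $\mathbf R$ gives $\sum r_ir_i^*=\sum r_i^*r_i=2$. The same computation shows that for $\phi\in\operatorname{End}_{\mathbf Z}(V)$,
$$\phi^\natural=D\sum_ir_i\phi r_i^*\in\operatorname{End}_\Gamma(V).$$
If $\phi$ commutes with $\Gamma$ modulo $N$, then $\phi^\natural\equiv2D\phi\pmod N$.

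**Proof of Theorem A.** For (1), apply the preceding discussion to $A\times A'$. Lift a Galois-equivariant map $A[N]\to A'[N]$ to a linear map $\phi$ of homology lattices. By (18), $\phi^\natural$ is a homomorphism $A\to A'$ over $K'$. The sum of its Galois conjugates is defined over $K$. It induces $m$ times the given map, where $m=2D[K':K]$.

For (2), suppose the given map is an isomorphism. On homology, the resulting homomorphism has determinant congruent to $m^{2\dim A}$ times a unit modulo $N$. If $N>m^{2n}$, this determinant is nonzero, so the homomorphism is an isogeny.

For (3), the map $\phi\mapsto\phi^\natural/(2D)$ is the orthogonal projection onto $\operatorname{End}_\Gamma(V_{\mathbf Q})$ for the trace form. The lattice $\operatorname{End}_{\mathbf Z}(V)$ is unimodular, and $\operatorname{End}_\Gamma(V)$ is saturated in it. So the projection maps $\operatorname{End}_{\mathbf Z}(V)$ onto the dual of $\operatorname{End}_\Gamma(V)$. The discriminant group is therefore killed by $2D$, and has order at most $(2D)^{4n^2}$. ∎

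**Proof of Corollary B.** For (1), a geometrically non-simple surface without isotrivial factors is of Hilbert type. A simple abelian surface in characteristic zero has endomorphism algebra $\mathbf Q$, a real quadratic field, an indefinite rational quaternion algebra, or a quartic CM field. The first case is trivial and the last is isotrivial. In the other two cases the algebra contains a real quadratic field, so A(3) applies.

For (2), lift the curve to full level $3$. This multiplies its gonality by at most $3^{4d}$ and gives a non-isotrivial family with multiplication by $\mathcal O_F$. If the discriminant of $F$ exceeds the stated bound, A(3) shows that the generic geometric endomorphism ring cannot be $\mathcal O_F$. The curve therefore lies in a locus of extra endomorphisms, which is a proper special subvariety. ∎

## References

- [Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, IMRN (1996).
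- [BT1] B. Bakker, J. Tsimerman, *p-torsion monodromy representations of elliptic curves over geometric function fields*, Ann. of Math. 184 (2016), 709–744.
- [BT2] B. Bakker, J. Tsimerman, *On the Frey–Mazur conjecture over low genus curves*, arXiv:1309.6568.
- [BT3] B. Bakker, J. Tsimerman, *The geometric torsion conjecture for abelian varieties with real multiplication*, arXiv:1504.02090.
- [Ca] D. Carlton, *Moduli for pairs of elliptic curves with isomorphic N-torsion*, arXiv preprint (1999).
- [CS] A. C. Cojocaru, F. Saia, *Effective surjectivity of Galois representations of products of elliptic curves over function fields*, with an appendix with B. Bakker, arXiv:2510.20910.
- [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [GNY] A. Grigor'yan, Y. Netrusov, S.-T. Yau, *Eigenvalues of elliptic operators and geometric applications*, Surveys in Differential Geometry IX (2004).
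- [HT] J.-M. Hwang, W.-K. To, *Volumes of complex analytic subvarieties of Hermitian symmetric spaces*, Amer. J. Math. 124 (2002).
- [Li] Z. Li, *Low genus curves on compact Shimura surfaces*, arXiv:2502.11582.
- [LY] N. Looper, J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.
- [MS] J. H. Michael, L. M. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbf R^n$*, Comm. Pure Appl. Math. 26 (1973).
- [OSZ] M. Orr, A. Skorobogatov, Yu. Zarhin, *On uniformity conjectures for abelian varieties and K3 surfaces*, Amer. J. Math. 143 (2021).
- [Sa] F. Sajadi, *Frey–Mazur theorem for semistable elliptic curves over function fields*, arXiv:2610.21529.
- [Si] A. Silverberg, *Fields of definition for homomorphisms of abelian varieties*, J. Pure Appl. Algebra 77 (1992).
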